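# Confined subgroups and approximate lattices in Neretin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader, Caprace, Gelander and Mozes proved that Neretin's group $G$ has no lattices, and Zheng proved that it has no non-trivial invariant random subgroups. We prove a dichotomy for the random conjugates of an arbitrary subgroup, or approximate subgroup, of $G$, which implies both theorems. We deduce a complete classification of the confined closed subgroups and of the uniformly recurrent subgroups of $G$. In particular, no discrete subgroup is confined. We also deduce that $G$ has no approximate lattice, and that $G\times H$ has no lattice for any locally compact group $H$.

## 1. Introduction

### 1.1 Setting

Fix $d,k\ge2$. Let $X$ be the space of ends of the rooted tree whose root has $k$ children and whose other vertices have $d$ children. A *ball of level* $n\ge1$ is the set of ends below a vertex at distance $n$ from the root. Let $X_n$ be the set of these balls. A *similarity* is a bijection between two balls induced by an isomorphism of the corresponding rooted subtrees.

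The Neretin group $G=\mathcal N_{d,k}$ consists of the homeomorphisms of $X$ that are similarities on the members of some partition of $X$ into balls. The group studied in [BCGM] is the case $k=2$.

Let $O_n\le G$ be the group of elements that permute the balls of level $n$ by similarities. Let $\pi_n:O_n\to\operatorname{Sym}(X_n)$ be the natural surjection and $U_n$ its kernel. The groups $O_n$ and $U_n$ are compact and open, and the $U_n$ form a basis of identity neighbourhoods. Put $O=\bigcup_nO_n$. The group $G$ is second countable, compactly generated and simple, hence unimodular [Ka, CDM].

For $g\in G$ and $x\in X$, put $D(g,x)=\operatorname{level}(gB)-\operatorname{level}(B)$, where $B\ni x$ is any sufficiently small ball. This is a locally constant cocycle. For a finite set $F\subset X$, let $G_{(F)}$ be its setwise stabiliser, and put
$$J_F=\{g\in G:\ gx=x\text{ and }D(g,x)=0\text{ for all }x\in F\},\qquad O_F=O\cap J_F .$$
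Thus $J_\emptyset=G$, and $O_F$ is the pointwise stabiliser of $F$ in $O$.

We use the following standard notions.

- A closed subgroup is *confined* if some compact subset of $G\setminus\{1\}$ meets all its conjugates. Equivalently, its conjugates do not accumulate at $\{1\}$ in the Chabauty space $\operatorname{Sub}(G)$.
- A *uniformly recurrent subgroup* (URS) is a minimal non-empty closed conjugation-invariant subset of $\operatorname{Sub}(G)$.
- An *invariant random subgroup* (IRS) is a conjugation-invariant probability measure on $\operatorname{Sub}(G)$.
- A *$\kappa$-approximate subgroup* is a set $\Lambda=\Lambda^{-1}\ni1$ such that $\Lambda^2$ is covered by $\kappa$ left translates of $\Lambda$. It is *discrete* if it meets each compact set in a finite set. Its powers are then also discrete approximate subgroups.

### 1.2 Previous results

1. Bader, Caprace, Gelander and Mozes [BCGM] proved that Neretin's group has no lattice. Lederle [Le] extended this to certain coloured Neretin groups.
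2. Zheng [Zh] proved that its only ergodic IRSs are $\delta_{\{1\}}$ and $\delta_G$. She also treated all coloured Neretin groups.
3. Caprace, Le Boudec and Matte Bon [CLM] proved non-confinement for a class of subgroups of $G$ that includes the relatively amenable ones. Motivated by the problem of understanding all confined subgroups, they also classified the closed cocompact subgroups.

For discrete groups of homeomorphisms, confined subgroups are controlled by the commutator lemma of Le Boudec and Matte Bon [LM1, LM2]. That lemma fails for general non-discrete groups [CLM, §3]. To my knowledge, it was not known whether $G$ has a discrete confined subgroup, what its URSs are, or whether it has an approximate lattice.

### 1.3 New results

Let $\mu_n$ be the Haar probability measure of $O_n$. For $\Lambda\subset G$ and a compact open set $P\subset G\setminus\{1\}$, put
$$q_n(\Lambda,P)=\mu_n\{g\in O_n:\ g\Lambda g^{-1}\cap P\ne\emptyset\}.$$
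Every compact subset of $G\setminus\{1\}$ lies in such a $P$.

**Theorem A.** *Every approximate subgroup $\Lambda$ of $G$ satisfies at least one of the following.*

- *(a) $q_n(\Lambda,P)\to0$ for every compact open $P\subset G\setminus\{1\}$.*
- *(b) The closure of $\Lambda^8$ contains $O_F$ for some finite $F\subset X$.*

So a closed subgroup either contains some $O_F$, or its random conjugates converge to $\{1\}$ in probability. No invariant measure, cocompactness or amenability is assumed.

**Theorem B.** *Let $\Lambda$ be a discrete approximate subgroup of $G$.*

1. *$\Lambda$ satisfies (a). In particular, no discrete subgroup of $G$ is confined.*
2. *$|\Lambda\cap O_n|/[O_n:O_1]\to0$.*
3. *There is no Borel set $W$ of finite Haar measure with $\Lambda W=G$.*
4. *There is a symmetric probability measure $\rho$ on $G$, with continuous density and generating support, such that $\delta_\emptyset$ is the only $\rho$-stationary probability measure on the hull of $\Lambda$.*

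*Moreover, for every locally compact group $H$, the group $G\times H$ has no lattice.*

The *hull* is the closure of $\{g\Lambda:g\in G\}$ in the Chabauty–Fell space of closed subsets of $G$. Part 3 excludes uniform approximate lattices and Hrushovski's approximate lattices of finite covolume [Hr]. For subgroups, it is the theorem of [BCGM]. Part 4 excludes the strong approximate lattices and the approximate lattices of Björklund and Hartnick [BH]. See [Ma] for a comparison of these notions.

**Theorem C.** *A closed subgroup $H\le G$ is confined if and only if $J_F\le H\le G_{(F)}$ for some finite set $F\subset X$.*

Since $G_{(F)}/J_F\cong\mathbb Z^F\rtimes\operatorname{Sym}(F)$, this lists all confined closed subgroups.

For $x\in X$ and $j\ge0$, put $H_{x,j}=\{g\in G:gx=x,\ D(g,x)\in j\mathbb Z\}$.

**Theorem D.** *The URSs of $G$ are $\{\{1\}\}$, $\{G\}$, and $\mathcal H_j=\{H_{x,j}:x\in X\}$ for $j=0,1,2,\dots$. For every minimal compact $G$-space $Y$, one of the following holds:*

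- *$Y$ is a point;*
- *the points with trivial stabiliser form a dense $G_\delta$ in $Y$;*
- *there is a continuous $G$-map $f:Y\to X$ such that $J_{\{f(y)\}}$ fixes $y$, for all $y\in Y$.*

Section 7 also derives Zheng's theorem for $G$ from Theorem A.

### 1.4 Method and credit

The idea of finding large alternating groups in the quotients $\operatorname{Sym}(X_n)$ comes from [BCGM]. Random conjugation in these quotients, and estimates for random subsets of a level, are used in [Zh]. The elements $h_\delta^{-1}h_\gamma$ of Section 4 are modelled on [LM1, LM2].

The main new ingredient is Lemma 4, a counting substitute for the commutator lemma. It tolerates the errors that arise because a confining set is compact rather than finite.

For subgroups the proof is elementary. It uses neither Babai's bounds on primitive groups, as [BCGM] does, nor the Praeger–Saxl bound, as [Zh] does. For approximate subgroups we also use the Breuillard–Green–Tao theorem.

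## 2. Preliminaries

We record three facts about $G$.

**(T1)** *Let $B_1,\dots,B_r$ and $B_1',\dots,B_r'$ be two families of disjoint balls, and let $f_i:B_i\to B_i'$ be similarities. If neither family covers $X$, the $f_i$ extend to an element of $G$. If $B_i$ and $B_i'$ have the same level for all $i$, they extend to an element of $O$.*

Indeed, every partition of $X$ into balls has cardinality congruent to $k$ modulo $d-1$. So in the first case the two complements can be cut into the same number of balls. In the second case they consist of the same number of balls of level $n$, for large $n$.

In particular, the homomorphism $G_{(F)}\to\mathbb Z^F\rtimes\operatorname{Sym}(F)$ given by $D$ and the action on $F$ is onto. Its kernel is $J_F$.

**(T2)** *Let $n\ge m$, and let $\Omega\subset X_n$ be $U_m$-invariant. The group induced by $U_m$ on $\Omega$ has order at most $(d!)^{|\Omega|}$, and has no simple subquotient of order greater than $d!$.*

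Indeed, it has a subnormal series with at most $|\Omega|$ factors, each isomorphic to $\operatorname{Sym}(d)$.

**(T3)** *Let $g\in J_F$. For all large $r$, the map equal to the identity on the balls of level $r$ that meet $F$, and to $g$ elsewhere, belongs to $gU_r$.*

This is immediate from the definitions. Consequently $J_F$ is the closure of the group $G_F^0$ of elements that are trivial on a neighbourhood of $F$.

We use the following form of [BGT, Theorem 1.6].

> If $A$ is a finite $\kappa$-approximate subgroup of a group $Q$, there are subgroups $N\trianglelefteq L\le Q$ such that $N\subset A^4$, the quotient $L/N$ is nilpotent, and $A$ is covered by a number of left cosets of $L$ bounded in terms of $\kappa$ alone.

**Lemma 1.** *For every $\kappa$ there is $t$ with the following property. Let $\Lambda\subset G$ be a $\kappa$-approximate subgroup, let $K\le G$, and let $\pi:K\to Q$ be a homomorphism to a finite group. Then there is $L\le Q$ such that:*

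- *(i) $\pi(\Lambda^8\cap K)$ is covered by $t$ left cosets of $L$;*
- *(ii) every perfect subgroup of $L$ is contained in $\pi(\Lambda^8\cap K)$.*

*Proof.* The set $\Lambda^j$ is covered by $\kappa^{j-1}$ left translates of $\Lambda$. If $y\in x\Lambda\cap K$, then $x\Lambda\cap K\subset y(\Lambda^2\cap K)$. Hence $\pi(\Lambda^j\cap K)$ is covered by $\kappa^{j-1}$ left translates of $A=\pi(\Lambda^2\cap K)$.

Taking $j=4$ shows that $A$ is a $\kappa^3$-approximate subgroup. Let $N$ and $L$ be given by the quoted theorem. Taking $j=8$ gives (i). A perfect subgroup of $L$ lies in $N\subset A^4\subset\pi(\Lambda^8\cap K)$, which gives (ii). ∎

If $\Lambda$ is a subgroup, one simply takes $L=\pi(\Lambda\cap K)$.

## 3. Finite symmetric groups

In this section $\Omega$ is a set of size $M$. For $Z\subset\Omega$, the groups $\operatorname{Sym}(Z)$ and $\operatorname{Alt}(Z)$ act trivially outside $Z$.

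A *cell* of $L\le\operatorname{Sym}(\Omega)$ is a maximal subset $Z$ with $|Z|\ge3$ and $\operatorname{Alt}(Z)\le L$. The alternating groups on two intersecting sets of size at least 3 generate the alternating group on their union. Hence distinct cells are disjoint. The support of every 3-cycle of $L$ lies in a cell, and the normaliser of $L$ permutes the cells.

**Lemma 2.** *Let $C\ge1$ and $\varepsilon=1/(6C)$. For $M$ large in terms of $C$, every $L\le\operatorname{Sym}(\Omega)$ of index at most $C^M$ has a cell of size at least $\varepsilon M$.*

*Proof.* Let $Y$ be the set of points lying in no cell. We bound $|Y|$ by Bochert's classical argument (see [DM, §3.3]). Choose $\Delta\subset Y$ of maximal cardinality such that $L\cap\operatorname{Sym}(\Delta)=1$.

Suppose $|Y\setminus\Delta|>|\Delta|$. Then some $1\ne a\in L$ is supported in $Y\setminus\Delta$. Let $x$ be a point moved by $a$. Some $1\neq b\in L$ is supported in $\Delta\cup\{x\}$, and it must move $x$. The supports of $a$ and $b$ meet in exactly one point, so $[a,b]$ is a 3-cycle supported in $Y$. This is impossible.

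Thus $|\Delta|\ge|Y|/2$. Since $|\Delta|!\le[\operatorname{Sym}(\Omega):L]\le C^M$, we get $|Y|\le\varepsilon M$ for large $M$.

Suppose all cells have size less than $\varepsilon M$, and let $c_b$ be the number of cells of size $b$. Then
$$|L|\le|Y|!\prod_b(b!)^{c_b}c_b!\le(\varepsilon M)^{|Y|}\prod_b\big(bM^{1/b}\big)^{bc_b}.$$
For large $M$ and $3\le b\le\varepsilon M$ we have $bM^{1/b}\le2\varepsilon M$. Indeed, $M^{1/b}\le2$ if $b\ge\log_2M$, and otherwise $bM^{1/b}\le M^{1/3}\log_2M$. Hence $|L|\le(2\varepsilon M)^M$. Since $M!\ge(M/e)^M$, the index of $L$ is at least $(3C/e)^M>C^M$, a contradiction. ∎

**Lemma 3.** *For $\theta,\eta\in(0,1)$ there is $s$ with the following property. Let $\Omega_0,Z\subset\Omega$ with $|\Omega_0|=\theta M$, and let $\sigma$ be uniformly distributed in $\operatorname{Sym}(\Omega)$. If $|\sigma Z\cap\Omega_0|$ takes some value with probability at least $\eta$, then $\min(|Z|,M-|Z|)\le s$.*

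*Proof.* Put $z=|Z|$. The value $j$ has probability $p_j=\binom{\theta M}{j}\binom{(1-\theta)M}{z-j}/\binom Mz$. Writing $j=\theta z+w$, we have, when $p_j>0$,
$$\frac{p_{j+1}}{p_j}=\frac{(\theta(M-z)-w)\,((1-\theta)z-w)}{(\theta z+w+1)\,((1-\theta)(M-z)+w+1)}.$$
This ratio is less than 1 for $w\ge0$ and greater than 1 for $w\le-1$. So the maximum of $p_j$ is attained with $|w|\le1$.

For $w$ in any bounded range, the ratio tends to 1 uniformly as $\min(z,M-z)\to\infty$. Fix an integer $r>2/\eta$. Once $\min(z,M-z)$ is large, $r$ consecutive $p_j$ are at least half the maximum. The maximum is then at most $2/r<\eta$. ∎

**Lemma 4.** *For $c\ge1$ and $\theta,\eta\in(0,1)$ there is $s$ such that the following holds for all large $M$. Let $A,A'\le\operatorname{Sym}(\Omega)$ have order at most $c^M$, and suppose that $A$ preserves a subset $\Omega_0$ of size $\theta M$. Let $S\subset\operatorname{Sym}(\Omega)$ with $|S|\ge\eta M!$. Suppose that a subgroup $L\le\operatorname{Sym}(\Omega)\times\operatorname{Sym}(\Omega)$ meets*
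$$(\delta^{-1}A\gamma)\times(A'\delta\gamma^{-1}A')$$
*for all $\gamma,\delta\in S$. Then $L\ge\operatorname{Alt}(Z)\times1$ for some $Z$ with $|\Omega\setminus Z|\le s$.*

*Proof.* Let $L_1,L_2$ be the two projections of $L$. Put $N_1=\{a:(a,1)\in L\}$ and $N_2=\{b:(1,b)\in L\}$. Then $N_1\trianglelefteq L_1$ and $|L|=|L_1||N_2|=|L_2||N_1|$.

For each $(\gamma,\delta)\in S^2$, choose $(a,b)\in L$, $u\in A$ and $v,w\in A'$ with
$$a=\delta^{-1}u\gamma,\qquad b=v\delta\gamma^{-1}w.$$
These equations give
$$\gamma=u^{-1}\delta a,\qquad \delta a^{-1}\delta^{-1}=v^{-1}bw^{-1}u^{-1}.\tag{1}$$
Given $(a,b,u,v,w)$, the second equation confines $\delta$ to one coset of the centraliser $C(a)$ in $\operatorname{Sym}(\Omega)$. The first equation then determines $\gamma$.

For each $a$ there are at most $|N_2|$ choices of $b$. The sum of $|C(a)|$ over $a\in\operatorname{Sym}(\Omega)$ is $M!$ times the number of partitions of $M$, so it is at most $2^MM!$. Therefore
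$$|S|^2\le c^{3M}\,|N_2|\,2^MM!.$$

Now fix $\delta\in S$. By (1) we have $S\subset A\delta L_1$, so $|L_1|\ge|S|/c^M$. It follows that
$$|N_1|\ge\frac{|L_1||N_2|}{M!}\ge\frac{\eta^3M!}{(2c^4)^M}.$$
For large $M$, Lemma 2 with $C=3c^4$ gives a cell $Z$ of $N_1$ with $|Z|\ge\varepsilon M$, where $\varepsilon=1/(18c^4)$.

The group $L_1$ permutes the cells of $N_1$, so $Z$ has at most $1/\varepsilon$ images under $L_1$. For $\gamma=u^{-1}\delta a\in S$ we have $|\gamma Z\cap\Omega_0|=|\delta aZ\cap\Omega_0|$, because $u$ preserves $\Omega_0$. Hence $\gamma\mapsto|\gamma Z\cap\Omega_0|$ takes at most $1/\varepsilon$ values on $S$. One value is therefore taken by at least $\varepsilon\eta M!$ permutations.

By Lemma 3, $\min(|Z|,M-|Z|)\le s$ for some $s=s(c,\theta,\eta)$. Since $|Z|\ge\varepsilon M$, we get $M-|Z|\le s$ for large $M$. ∎

## 4. Proof of Theorem A

**Proposition 5.** *Let $\kappa\ge1$ and $\eta_0>0$, and let $P\subset G\setminus\{1\}$ be compact open. There are $s$ and $n_0$ with the following property. If $\Lambda$ is a $\kappa$-approximate subgroup, $n\ge n_0$ and $q_n(\Lambda,P)\ge\eta_0$, then*
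$$\operatorname{Alt}(Z)\subset\pi_n(\Lambda^8\cap O_n)\quad\text{for some }Z\subset X_n\text{ with }|X_n\setminus Z|\le s.$$

*Proof.* All constants, and the meaning of "$n$ large", depend only on $d,k,\kappa,\eta_0$ and $P$. Let $t=t(\kappa)$ be as in Lemma 1.

**Step 0: set-up.** Every $p\ne1$ restricts to a similarity from some ball $B'$ onto a disjoint ball $B$. Let $\ell'$ and $\ell$ be their respective levels, and choose $m>\max(\ell,\ell')$. Finitely many of the resulting cosets $pU_m$ cover $P$. So we may fix $p,B,B',m$ and assume that
$$q_n(\Lambda,pU_m)\ge2\eta$$
for a constant $\eta>0$.

Put $n'=n-\ell+\ell'$, and take $n$ so large that $n,n'\ge m$. Let $\Omega\subset X_n$ be the set of balls of level $n$ in $B$, and let $M=|\Omega|$. Then $p^{-1}\Omega$ is the set of balls of level $n'$ in $B'$.

Let $R$ be the group of elements of $O_n$ supported in $B$. Then $R'=p^{-1}Rp$ is the group of elements of $O_{n'}$ supported in $B'$. Let $V$ be the group of elements of $U_m$ supported outside $B\cup B'$, and put
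$$K=R\times R'\times V.$$
We have $U_m\le K\le O_r$, where $r=\max(n,n')$.

Let $\alpha:K\to\operatorname{Sym}(\Omega)$ be the action on $\Omega$. Let $\beta:K\to\operatorname{Sym}(\Omega)$ be the action on $p^{-1}\Omega$, transported to $\Omega$ by $p$. Both factor through the finite group $Q=\pi_r(K)$, and we use the same letters for the induced maps. We have
$$\alpha(R')=\beta(R)=1,\qquad\beta(p^{-1}\gamma p)=\alpha(\gamma)\quad(\gamma\in R).$$

The kernel of $\beta$ on $R'$ lies in $U_{n'}\le U_m$. Hence
$$\ker\beta\le O_n,\qquad\pi_n(\ker\beta)\le\operatorname{Sym}(\Omega)\times W,\tag{2}$$
where $W$ is the group induced by $U_m$ on $X_n\setminus\Omega$. On $\ker\beta$, the map $\pi_n$ factors through $\pi_r$, since $r\ge n$.

For $g\in O_n$, put $\Lambda_g=g\Lambda g^{-1}$ and
$$R_g=\{\gamma\in R:\ \gamma\Lambda_g\gamma^{-1}\cap pU_m\ne\emptyset\}.$$
Call $g$ *good* if $R_g$ has normalised Haar measure at least $\eta$ in $R$. By Fubini's theorem and the invariance of $\mu_n$, the average measure of $R_g$ is $q_n(\Lambda,pU_m)\ge2\eta$. So the good elements have $\mu_n$-measure at least $\eta$.

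**Step 1.** *There is a constant $s_1$ such that, for $n$ large and $g$ good, some $Z_g\subset\Omega$ satisfies $|\Omega\setminus Z_g|\le s_1$ and $\operatorname{Alt}(Z_g)\subset\pi_n(\Lambda_g^8\cap O_n)$.*

Since $\alpha$ maps $R$ onto $\operatorname{Sym}(\Omega)$, there is $S_0\subset R_g$ of size at least $\eta M!$ on which $\alpha$ is injective. For $\gamma\in S_0$, choose $u_\gamma\in U_m$ with
$$h_\gamma:=\gamma^{-1}pu_\gamma\gamma\in\Lambda_g.$$
For $\gamma,\delta\in S_0$,
$$h_\delta^{-1}h_\gamma=\delta^{-1}\cdot u_\delta^{-1}\cdot(p^{-1}\delta\gamma^{-1}p)\cdot u_\gamma\cdot\gamma.$$
All five factors lie in $K$, so $h_\delta^{-1}h_\gamma\in\Lambda_g^2\cap K$. Write $\bar\gamma=\alpha(\gamma)$, $A=\alpha(U_m)$ and $A'=\beta(U_m)$. Then
$$\alpha(h_\delta^{-1}h_\gamma)\in\bar\delta^{-1}A\bar\gamma,\qquad\beta(h_\delta^{-1}h_\gamma)\in A'\bar\delta\bar\gamma^{-1}A'.\tag{3}$$

Apply Lemma 1 to $\Lambda_g$ and $\pi_r:K\to Q$, obtaining $L\le Q$. Fix $\gamma_0\in S_0$. There is $S\subset S_0$ with $|S|\ge\eta M!/t$ such that the elements $\pi_r(h_{\gamma_0}^{-1}h_\gamma)$, for $\gamma\in S$, lie in a single left coset of $L$. Thus $\pi_r(h_\delta^{-1}h_\gamma)\in L$ for all $\gamma,\delta\in S$.

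By (T2), the groups $A$ and $A'$ have order at most $(d!)^M$. Since $m>\ell$, the group $A$ preserves the set of $M/d$ members of $\Omega$ lying in a given ball of level $\ell+1$ in $B$. By (3), Lemma 4 applies to the group $(\alpha,\beta)(L)$ and the set $\alpha(S)$. It gives a constant $s_1$ and a set $Z_g$ with $|\Omega\setminus Z_g|\le s_1$ such that
$$\operatorname{Alt}(Z_g)\times1\le(\alpha,\beta)(L).$$

Choose a subgroup $E\le L$ that is minimal subject to $\beta(E)=1$ and $\alpha(E)=\operatorname{Alt}(Z_g)$. For large $n$, the group $\operatorname{Alt}(Z_g)$ is non-abelian simple of order greater than $d!$. By minimality, $E$ is perfect.

By (2), the action on $X_n\setminus\Omega$ defines a homomorphism $\psi:E\to W$. The group $\alpha(\ker\psi)$ is normal in $\operatorname{Alt}(Z_g)$. If it were trivial, $\operatorname{Alt}(Z_g)$ would be a subquotient of $W$, contrary to (T2). So it equals $\operatorname{Alt}(Z_g)$, and minimality gives $\ker\psi=E$.

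By Lemma 1(ii), every element of $E$ lifts to $\Lambda_g^8\cap K$. These lifts lie in $\ker\beta\le O_n$ and act trivially on $X_n\setminus\Omega$. Their images under $\pi_n$ therefore make up $\operatorname{Alt}(Z_g)$. This completes Step 1.

**Step 2: from one ball to the whole level.** Apply Lemma 1 to $\Lambda$ and $\pi_n:O_n\to\operatorname{Sym}(X_n)$, obtaining a group $L^*$. For good $g$, Step 1 gives
$$\operatorname{Alt}(g^{-1}Z_g)\subset\pi_n(\Lambda^8\cap O_n).$$
By Lemma 1(i), $L^*$ meets this alternating group in a subgroup of index at most $t$. For large $n$, this forces $\operatorname{Alt}(g^{-1}Z_g)\le L^*$. Hence $g^{-1}Z_g$ lies in a cell of $L^*$ of size at least $M/2$.

The ratio $\theta=M/|X_n|=1/|X_\ell|$ is a constant in $(0,1)$, and there are at most $2/\theta$ such cells. So one of them, say $Z$, satisfies
$$\mu_n\{g:\ M-s_1\le|gZ\cap\Omega|\le M\}\ge\eta\theta/2.$$
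The permutation $\pi_n(g)$ is uniformly distributed in $\operatorname{Sym}(X_n)$, and one value of $|gZ\cap\Omega|$ has probability at least $\eta\theta/(2s_1+2)$. By Lemma 3, $\min(|Z|,|X_n\setminus Z|)$ is bounded by a constant $s$.

Since $|Z|\ge M/2$, we have $|X_n\setminus Z|\le s$ for large $n$. Finally, $\operatorname{Alt}(Z)$ is a perfect subgroup of $L^*$, so Lemma 1(ii) finishes the proof. ∎

**Proof of Theorem A.** Suppose (a) fails. Proposition 5 gives $s$ and, for infinitely many $n$, a set $Z_n\subset X_n$ with
$$|X_n\setminus Z_n|\le s,\qquad \operatorname{Alt}(Z_n)\subset\pi_n(\Lambda^8\cap O_n).$$
Pass to a subsequence along which the number of omitted balls is constant and, after they are enumerated, each converges to a point of $X$. Let $F$ be the finite set of limit points.

Let $x\in O_F$, and let $r$ be large. By (T3), there is $x'\in xU_r\cap O_r$ that is trivial on the balls of level $r$ meeting $F$. Take $n>r$ far enough along the subsequence that these balls contain all members of $X_n\setminus Z_n$. Then $\pi_n(x')\in\operatorname{Sym}(Z_n)$.

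We may also assume that $Z_n$ contains two sibling balls. Their transposition is $\pi_n(u)$ for some $u\in U_{n-1}\le U_r$. One of $\pi_n(x')$ and $\pi_n(x'u)$ lies in $\operatorname{Alt}(Z_n)$. Since $U_n\le U_r$, it follows that $\Lambda^8$ meets $xU_r$. This holds for all large $r$, so $x\in\overline{\Lambda^8}$. ∎

## 5. Proof of Theorem B

Normalise the Haar measure of $G$ by $\operatorname{vol}(O_1)=1$.

**Part 1.** The set $\Lambda^8$ is closed and meets $O_1$ in a finite set, whereas $O_F\cap O_1$ is infinite. So (b) fails and (a) holds.

**Part 2.** We may assume that $\Lambda$ contains some $\lambda_0\ne1$. Choose $r$ with $\Lambda^2\cap U_r=\{1\}$. Then $P=U_r\lambda_0U_r$ is compact open and does not contain 1.

Let $g=u\lambda$ with $u\in U_r$ and $\lambda\in\Lambda\cap O_n$. Then $g\Lambda^3g^{-1}$ contains $g(\lambda^{-1}\lambda_0\lambda)g^{-1}=u\lambda_0u^{-1}\in P$. The cosets $U_r\lambda$ are pairwise distinct, so
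$$\frac{|\Lambda\cap O_n|}{[O_n:U_r]}\le q_n(\Lambda^3,P).$$
The right side tends to 0, by Part 1 applied to $\Lambda^3$.

**Part 3.** Suppose $\Lambda W=G$. Put $W_x=W\cap xO_n$, where $x$ runs over representatives of $G/O_n$. If $\lambda W_x$ meets $O_n$, then $\lambda\in O_nx^{-1}$. Two such elements $\lambda,\lambda'\in\Lambda$ satisfy $\lambda'\lambda^{-1}\in\Lambda^2\cap O_n$. Hence
$$\operatorname{vol}(O_n)\le|\Lambda^2\cap O_n|\sum_x\operatorname{vol}(W_x)=|\Lambda^2\cap O_n|\operatorname{vol}(W).$$
Part 2, applied to $\Lambda^2$, gives $\operatorname{vol}(W)=\infty$.

**Part 4.** Every $\Pi$ in the hull satisfies $\Pi^{-1}\Pi\subset\Lambda^2$, because $\Lambda^2$ is closed. So for $x\in G$,
$$\mu_n\{g:g\Pi\cap O_1x\ne\emptyset\}\le\frac{|\Pi\cap O_nx|}{[O_n:O_1]}\le\frac{|x\Lambda^2x^{-1}\cap O_n|}{[O_n:O_1]}.$$
By Part 2, for every compact $C\subset G$,
$$\epsilon_n(C):=\sup_\Pi\ \mu_n\{g:g\Pi\cap C\ne\emptyset\}\longrightarrow0.$$

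We now follow the inductive scheme of Kaimanovich and Vershik [KV]. Let $C_1\subset C_2\subset\cdots$ be compact open sets exhausting $G$. Choose $r_j$ with $(1-2^{-j})^{r_j}\le1/j$. Let $\rho_0$ be normalised Haar measure on a compact open symmetric generating set containing 1.

Given $\rho_0,\dots,\rho_{j-1}$, put $T_j=(\bigcup_{i<j}\operatorname{supp}\rho_i)^{r_j}$. Choose $n_j$, larger than its predecessors, such that $\epsilon_n(T_j^{-1}C_j)\le1/j$ for all $n\ge n_j$. Put $\rho_j=\mu_{n_j}$. The measure $\rho=\sum_{j\ge0}2^{-j-1}\rho_j$ is symmetric and has continuous density and generating support.

Sample independent elements $g_1,\dots,g_{r_j}$ from $\rho$, each by first choosing an index $i$ and then sampling from $\rho_i$. With probability at least $1-1/j$, some index is at least $j$. Let $g_a$ be the first sample with such an index. Then $g_1\cdots g_{a-1}\in T_j$. Conditionally on the indices and on the other samples, the set $g_a(g_{a+1}\cdots g_{r_j}\Pi)$ meets $T_j^{-1}C_j$ with probability at most $1/j$.

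Thus, for every $\Pi$, the set $g_1\cdots g_{r_j}\Pi$ meets $C_j$ with probability at most $2/j$. A $\rho$-stationary probability measure $\nu$ therefore satisfies $\nu\{\Pi:\Pi\cap C_j\ne\emptyset\}\le2/j$ for all $j$. Hence $\nu=\delta_\emptyset$.

**Products.** Suppose $\Gamma$ is a lattice in $G\times H$. We use the cut-and-project construction (cf. [BH]). Let $W\subset H$ be a compact symmetric identity neighbourhood, and put $\Gamma_W=\Gamma\cap(G\times W^2)$.

The set $W^4$ is covered by finitely many translates $wW$, and each $\Gamma\cap(G\times wW)$ lies in a left translate of $\Gamma_W$. So $\Gamma_W$ is an approximate subgroup. Its projection $\Lambda$ to $G$ is a discrete approximate subgroup, and the fibres of $\Gamma_W\to\Lambda$ have size at most $b=|\Gamma\cap(\{1\}\times W^4)|<\infty$.

The fibres of the map $O_n\times W\to(G\times H)/\Gamma$ have size at most $|\Gamma\cap(O_n\times W^2)|\le b\,|\Lambda\cap O_n|$. Hence
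$$\operatorname{vol}(O_n)\operatorname{vol}_H(W)\le b\,|\Lambda\cap O_n|\operatorname{covol}(\Gamma).$$
This contradicts Part 2. ∎

## 6. Proof of Theorem C

A *swap* is an element that exchanges two disjoint balls by a similarity and its inverse, and is trivial elsewhere. For a clopen set $Y\subset X$, let $G(Y)$ be the group of elements supported in $Y$. The next lemma is a form of the familiar generation of Thompson-like groups by transpositions.

**Lemma 6.** *Let $\mathcal P$ be a partition of a clopen set $Y$ into balls. Call a ball small if it lies in a member of $\mathcal P$. Then $G(Y)$ is generated by the swaps of small balls and the elements of $O$ supported in a small ball.*

*Proof.* Every partition of $Y$ into small balls is obtained from $\mathcal P$ by repeatedly replacing a ball by its $d$ children. The number $j$ of replacements is determined by the cardinality of the partition.

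We claim that, for two such partitions with the same $j$, some product of swaps of small balls maps the balls of the first onto the balls of the second by similarities. This is trivial for $j=0$. For $j>0$, undo the last replacement in each partition and apply induction. At most one more swap makes the two balls to be subdivided correspond. This proves the claim.

Given $g\in G(Y)$, choose a partition $\mathcal Q$ of $Y$ into small balls that $g$ maps by similarities onto small balls. By the claim, and by permuting the members of $\mathcal Q$, we can multiply $g$ by swaps of small balls so that it maps each member of $\mathcal Q$ to itself by a similarity. The result is a product of elements of $O$ supported in small balls. ∎

**Lemma 7.** *Let $H\le G$ be closed. Suppose that each conjugate of $H$ contains $O_{F'}$ for some finite set $F'$. Then $H\ge J_F$ for some finite $F$.*

*Proof.* Choose $F$ with $O_F\le H$, and fix $j\ge0$. By (T1), there are disjoint balls $B,B'$ whose levels differ by $j$, and an element $g\in G$ that maps them by similarities onto balls of equal level.

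The group $gHg^{-1}$ contains some $O_{F'}$. So at every sufficiently deep level it contains a swap of two balls of that level, one in $gB$ and one in $gB'$, both missing $F'\cup gF$. Conjugating back, we see that for all large $a$ the group $H$ contains a swap of two balls that miss $F$ and have levels $a$ and $a+j$.

By (T1), any two swaps of balls missing $F$ with the same pair of levels are conjugate under $O_F$. Also, a swap with levels $(a,a+j)$ is a product of $d$ swaps of sub-balls with levels $(a+1,a+1+j)$. Hence $H$ contains all swaps of balls missing $F$.

By Lemma 6, $H$ contains $G(Y)$ for every clopen $Y$ missing $F$. Thus $H\ge G_F^0$, and (T3) gives $H\ge J_F$. ∎

**Lemma 8.** *A closed subgroup $H$ containing $J_F$ and $J_{F'}$ contains $J_{F\cap F'}$.*

*Proof.* Let $Y$ be a non-empty clopen set missing $F\cap F'$. Choose a partition $\mathcal P$ of $Y$ into at least three balls, each of which misses $F$ or misses $F'$. Every element supported in a small ball then lies in $H$.

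Let $\tau$ be a swap of small balls $B,B'$. Choose a ball $B''$ disjoint from $B\cup B'\cup F\cup F'$, and a swap $\sigma$ of $B$ and $B''$. Then $\sigma\tau\sigma$ is a swap of $B''$ and $B'$. Both $\sigma$ and $\sigma\tau\sigma$ lie in $J_F\cup J_{F'}$, so $\tau\in H$.

Lemma 6 gives $G(Y)\le H$, and (T3) finishes the proof. ∎

**Proof of Theorem C.** Let $H$ be confined. Then every conjugate of $H$ fails (a). By Theorem A and Lemma 7, $H$ contains some $J_F$.

By Lemma 8, there is a smallest such set $F$, which we call $F(H)$. Since $gJ_Fg^{-1}=J_{gF}$, we have $F(gHg^{-1})=gF(H)$. In particular, $H$ preserves $F(H)$.

Conversely, suppose $H\ge J_F$. Choose $|F|+1$ non-trivial elements supported in pairwise disjoint balls. For each $g\in G$, one of these balls misses $gF$, so the corresponding element lies in $J_{gF}\le gHg^{-1}$. Thus $H$ is confined. ∎

## 7. Minimal actions and invariant random subgroups

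**Proof of Theorem D.** Write $J_x=J_{\{x\}}$ and $G_x^0=G_{\{x\}}^0$. Given a finite set $F$ and a point $x$, (T1) provides elements $g_i$ such that $g_iF$ lies in the ball of level $i$ around $x$. Then
$$\text{each element of }G_x^0\text{ lies in }g_iJ_Fg_i^{-1}\text{ for all large }i.\tag{4}$$

*The URSs.* Each $\mathcal H_j$ is a single conjugacy class. It is also a single orbit of the compact group $O_1$, which is transitive on $X$. So it is closed, and is a URS.

Let $\mathcal H\ne\{\{1\}\}$ be any URS. Its members are confined. By Theorem C, (4) and compactness, some $H\in\mathcal H$ contains $J_x$. If $F(H)=\emptyset$, then $H=G$ and $\mathcal H=\{G\}$. Otherwise $J_x\le H\le G_{(\{x\})}$. Since $G_{(\{x\})}/J_x\cong\mathbb Z$, we get $H=H_{x,j}$ for some $j$, and $\mathcal H=\mathcal H_j$.

*Minimal spaces.* Let $Y$ be a minimal compact $G$-space with more than one point. For compact $P\subset G\setminus\{1\}$, the set $Y_P=\{y:G_y\cap P=\emptyset\}$ is open.

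Suppose first that some stabiliser is not confined. Then every $Y_P$ is non-empty. Given a non-empty open set $V\subset Y$, write $Y=\bigcup_{i=1}^rt_iV$ and put $P'=\bigcup_it_iPt_i^{-1}$. A point of $Y_{P'}$ has the form $t_iv$ with $v\in V\cap Y_P$. So every $Y_P$ is dense. By Baire's theorem, the points with trivial stabiliser form a dense $G_\delta$.

Suppose now that all stabilisers are confined, and put
$$\mathcal R=\{(y,x)\in Y\times X:\ J_x\le G_y\}.$$
This set is $G$-invariant. It is closed, because $G_x^0$ is dense in $J_x$ and each element of $G_x^0$ lies in $G_{x'}^0$ for all $x'$ near $x$. It is non-empty by Theorem C and (4), so by minimality it projects onto $Y$.

If $(y,x)$ and $(y,x')$ lie in $\mathcal R$ with $x\ne x'$, Lemma 8 gives $G_y=G$, which is impossible. So $\mathcal R$ is the graph of a $G$-map $f:Y\to X$. This map is continuous because its graph is closed and $X$ is compact. ∎

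Finally, we recover Zheng's theorem for $G$, together with a statement that needs only $O$-invariance.

**Corollary 9.** *Let $\nu$ be an $O$-invariant probability measure on $\operatorname{Sub}(G)$. Then $\nu$-almost every $H$ is trivial or contains some $O_F$. If $\nu$ is $G$-invariant, then almost every $H$ is $\{1\}$ or $G$.*

*Proof.* The set $\mathcal D$ of closed subgroups satisfying (a) is Borel and $O$-invariant. For each compact open $P\subset G\setminus\{1\}$, invariance and dominated convergence give
$$\nu\{H\in\mathcal D:H\cap P\ne\emptyset\}=\int_{\mathcal D}q_n(H,P)\,d\nu(H)\longrightarrow0.$$
So almost every $H\in\mathcal D$ is trivial, and Theorem A gives the first assertion.

Suppose $\nu$ is $G$-invariant. Since $O$ has countable index in $G$, almost every non-trivial $H$ satisfies the hypothesis of Lemma 7, so $F(H)$ is defined. The map $H\mapsto F(H)$ is equivariant. It is Borel, because $F(H)$ misses a ball $B$ exactly when $G(B)\le H$.

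If $F(H)$ were non-empty with positive probability, a uniformly chosen point of $F(H)$ would give a $G$-invariant probability measure on $X$. By (T1), all balls would have the same measure, which is absurd. Hence almost every non-trivial $H$ contains $J_\emptyset=G$. ∎
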